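# Rigid Artinian algebras exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite-dimensional commutative local algebras, different from the ground field, that have no nontrivial first-order deformations. This settles the existence problem for rigid zero-dimensional singularities in characteristic zero and in all sufficiently large characteristics. The examples are graded of socle degree three, which is the smallest possible value in characteristic zero.

## 1. Introduction

The basic difficulty in classifying Artinian algebras is the appearance of moduli. Elias and Valla [EV] found one-parameter families already among complete intersections of length 10. They also found isomorphism classes that are isolated among algebras with the same Hilbert function; see [J1] for further results. Is there a local algebra that is isolated among *all* commutative algebras?

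A finite $k$-algebra $A$ is **rigid** if $T^1(A)=0$, that is, if every commutative flat deformation over $k[\varepsilon]=k[t]/(t^2)$ is trivial. The algebras $k^n$ are rigid. Rigid singularities of higher dimension are classical [Sch, Gr]. Whether a nonreduced finite algebra can be rigid is a long-standing problem; see [Al]. To my knowledge, the best previous results are the following.

* In characteristic zero, all algebras of length at most 7 are smoothable [CEVV]. The components of the Hilbert scheme of points are known up to length 10 [GKS].
* Iarrobino–Emsalem [IE], Shafarevich [Sh], Jelisiejew [J2], Satriano–Staal [SS] and others constructed local algebras all of whose small deformations remain local. These constructions do not give $T^1=0$.
* Aleksandrov [Al] gives nonexistence results for rigid Artinian algebras that are Gorenstein or almost complete intersections.

**Theorem.** *There is a standard graded Artinian $\mathbb Q$-algebra $A$ with Hilbert function $(1,a,b,4876)$ and socle $A_3$ such that $T^1(A)=0$. The embedding dimension $a$ can be taken arbitrarily large.*

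Consequently, some Hilbert schemes of points have a generically smooth component whose general points are all isomorphic to one fat point (Section 8). The examples are very large, and no constants have been optimized.

**Outline.** Section 3 constructs a family of trilinear forms with strong transversality properties. In Section 4 we choose a projective variety $X$ in the moduli space of this family. In Section 5 we take global sections over $X$, twisted by the ideal of a subscheme $\Sigma$, and obtain a single algebra $A$. Sections 6 and 7 show that $A$ is rigid if the pair $(X,\Sigma)$ is rigid. Such a $\Sigma$ is produced in Section 2 by von Staudt constructions, whose use in deformation theory goes back to Mnëv and Vakil [V].

**Conventions.** We work over $k=\overline{\mathbb Q}$ and make all choices over $\mathbb Q$. Formation of $T^1$ commutes with field extension. If $A=\operatorname{Sym}(V)/\mathfrak a$, then $T^1(A)$ is the quotient of $\operatorname{Hom}(\mathfrak a,A)$ by the restrictions of derivations $\operatorname{Sym}(V)\to A$.

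## 2. Rigidifying a variety by a subscheme

**Proposition 2.1.** *Let $X$ be a smooth, connected, arithmetically Cohen–Macaulay projective variety of dimension $300$, defined over $\mathbb Q$. There is a closed subscheme $\Sigma\subset X$ of codimension at least $3$, defined over $\mathbb Q$, such that every first-order deformation of the pair $(X,\Sigma)$ is trivial.*

*Proof.* Replace the coordinate ring by a Veronese subring $R$ that is generated by $R_1$ with quadratic relations. It is a Cohen–Macaulay domain. We have $H^2(\mathcal O_X)=0$ and $H^1(\mathcal O_X(j))=0$ for all $j$. Hence every first-order deformation of $X$ comes from a flat graded deformation $\tilde R$ of $R$.

**Step 1: a rigid system of equations.** A *system* consists of finitely many nonzero *elements* of $R_1\cup R_2$ and finitely many *relations* $(u;\mathbf g)$. Here $\mathbf g$ is a regular sequence of one or two elements, and $u$ is an element lying in $(\mathbf g)$.

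Call the system *rigid* if the following holds. Whenever the elements have homogeneous lifts to some $\tilde R$ with $\tilde u\in(\tilde{\mathbf g})$ for all relations, there is a trivialization $\tilde R\cong R[\varepsilon]$ in which each $\tilde f$ is a unit multiple of $f$.

Let $z,e_1,\dots,e_q\in R_j$ be linearly independent, with $q\ge2$. Assume that the *directions* $e_i$ and $e_i+e_l$ $(i\neq l)$ are prime elements. A *grid* consists of these directions and the *points* $z+\sum a_ie_i$, where $a_i$ ranges over a finite interval of integers containing $0$ and $1$. Its relations are $(e_i+e_l;e_i,e_l)$, and $(p+\delta;p,\delta)$ whenever $\delta$ is a direction and $p,p+\delta$ are points.

Suppose we have lifts satisfying these relations, and a linear lift $s:R_j\to\tilde R_j$. Call $f$ *aligned* if $\tilde f$ is a unit multiple of $s(f)$. We claim:

$$\text{if } z,\ e_i,\ z+e_i \text{ are aligned for all } i, \text{ then the whole grid is aligned.}\tag{2.1}$$

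An element is aligned if it occurs in two relations whose other members are aligned and span distinct planes. This applies first to $z+e_i+e_l$, and then to $e_i+e_l$. It then applies to the third vertex of any triangle $p,p+e_i,p+e_i+e_l$ with two aligned vertices. Claim (2.1) follows.

Choose finitely many rational pairs $(f,g)$ in $R_1$, each a regular sequence, with the following property: if a bilinear map $b:R_1\times R_1\to R_2$ satisfies $b(f,g)\in kfg$ for these pairs, then it does so for all pairs. This is possible because the conditions on $b$ are linear and such pairs are dense. Any such $b$ is a constant multiple of multiplication, since a linear map for which every vector is an eigenvector is scalar.

For $j=1,2$ take a general rational basis $z,e_1,\dots,e_q$ of $R_j$. Its directions are prime by Bertini. After dividing the $e_i$ by a common integer, we may choose the two grids to contain scalar multiples of all the chosen $f,g,fg$. Add the relations $(fg;f)$ and $(fg;g)$, rescaled accordingly.

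This system is rigid. By (2.1) there are linear lifts $s_1,s_2$ aligning all elements. Write $s_1(f)s_1(g)-s_2(fg)=\varepsilon b(f,g)$. The added relations give $b(f,g)\in kfg$ for the chosen pairs. After rescaling $s_2$ we therefore have $b=0$. Since $R$ has quadratic relations, $s_1$ extends to the required trivialization.

Call the elements and relations constructed so far *old*. Name $243$ of the basis vectors of $R_2$ as $e_{c,j}$, with $c\in\mathbb Z/3$ and $0\le j\le80$. Together with $z$ they form a regular sequence. For a large integer $t$, add the three grids with point sets
$$\Pi_c=\Big\{z+e_{c,0}+\sum_{j=1}^{80}a_je_{c,j}:0\le a_j<t\Big\}.$$
The enlarged system is still rigid, by (2.1). Let $Q_c$ be the $81$-dimensional span of $\Pi_c$. Linearly independent vectors in $Q_0\oplus Q_1\oplus Q_2$ form a regular sequence.

**Step 2: labels.** A *node* $\nu$ is an element $f$ or a relation $(u;\mathbf g)$. Put $\mathbf g_\nu=f$ or $\mathbf g_\nu=\mathbf g$, respectively. There are $O(t^{80})$ nodes, and $O(1)$ of them are old.

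We give each node a *label* $(\mathbf a_\nu,\mathbf a'_\nu)$ consisting of two *halves*, each a list of eight points of some $\Pi_c$. The ideals $(\mathbf g_\nu,\mathbf a_\nu)$ and $(\mathbf g_\nu,\mathbf a'_\nu)$ are the two *components* of $\nu$. The *marked elements* of a component are its listed generators, together with $u$ if $\nu=(u;\mathbf g)$. We require:

1. $(\mathbf g_\nu,\mathbf a_\nu,\mathbf a'_\nu)$ is a regular sequence.
2. If $f$ is marked in a component $I$ of a node other than $f$, then the label of $f$ is a regular sequence on $R/I$.
3. Any two halves span at least $15$ dimensions, and any three span at least $21$.

Choose labels successively for old elements, old relations, new elements and new relations. If $\mathbf g_\nu\subset Q_c$, draw its label at random from $\Pi_{c+1}$. Otherwise draw it from $\Pi_0$. Besides (1) and (3), impose the following conditions.

* No old element occurs in a label.
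* The label of an old element is regular modulo $(\mathbf g_\nu)$ for each old relation $\nu$.
* The label of a new element is regular modulo each component of each old node.
* The label of a relation $\nu$ is regular modulo $(\mathbf g_\nu,\mathbf a_f,\mathbf a'_f)$ for each member $f$ of $\nu$.

The last ideal is a complete intersection: for old $\nu$ this was imposed, and for new $\nu$ it follows from the independence of $Q_c$ and $Q_{c+1}$. These conditions give (2), except when $f$ belongs to the label of a new node $\nu$. In that case $\mathbf g_\nu$, the label of $\nu$ and the label of $f$ lie in $Q_c,Q_{c+1},Q_{c+2}$, so (2) is automatic.

Each choice is subject to $O(1)$ regularity conditions. The complete intersections involved have height less than $81$ and, by Bézout, $O(1)$ associated primes. Each prime meets each $Q_c$ in a proper subspace. So these conditions, and the avoidance of old elements, fail with probability $O(1/t)$.

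A random point of $\Pi_c$ lies in a given $r$-dimensional subspace with probability at most $t^{r-80}$. Hence a new half adds fewer than seven dimensions to some earlier half with probability $O(t^{80+2(16-80)})$. It adds fewer than six dimensions to some pair of earlier halves with probability $O(t^{160+3(24-80)})$. All these probabilities tend to zero. For large $t$, every successive choice is therefore possible.

**Step 3: the subscheme.** Let $I_\sigma$ run over all components, and let $\Sigma$ be defined by $\bigcap I_\sigma$. Each $\Sigma_\sigma=V(I_\sigma)$ is a complete intersection of codimension $9$ or $10$. By (3), it meets the others in codimension at least $15$ in $X$.

Let $(\tilde X,\tilde\Sigma)$ be a first-order deformation. It deforms $\Sigma_\sigma$ away from the other components. This deformation extends uniquely to all of $\Sigma_\sigma$, because locally it is a section of the normal bundle of a Cohen–Macaulay scheme, given outside codimension two. The extension has no embedded points, so it lies in $\tilde\Sigma$. All twists of the ideal sheaf of $\Sigma_\sigma$ have vanishing $H^1$, so we obtain a flat graded deformation $\tilde I_\sigma\subset\tilde R$ of $I_\sigma$.

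Suppose that $I_\sigma+I_\tau$ is a complete intersection and that $f\in I_\sigma\cap I_\tau$ is homogeneous. We claim that any homogeneous lifts $f_\sigma\in\tilde I_\sigma$ and $f_\tau\in\tilde I_\tau$ satisfy
$$f_\sigma-f_\tau\in\varepsilon(I_\sigma+I_\tau).\tag{2.2}$$
It suffices to check this at the minimal primes of $I_\sigma+I_\tau$. These have height at most $20$, so by (3) they contain no third component. There $f$ lies in the ideal of $\Sigma$, and so has a lift in $\tilde I_\sigma\cap\tilde I_\tau$. Flatness now gives (2.2).

By (2.2), each element $f$ has a lift $\tilde f$ lying in both deformed components of the node $f$. Suppose $f$ is marked in another component $I_\sigma$. By (2.2) and (2), we have $\tilde f-f_\sigma=\varepsilon r$ with
$$r\in(I_\sigma+(\mathbf a_f))\cap(I_\sigma+(\mathbf a'_f))=I_\sigma+(\mathbf a_f)(\mathbf a'_f).$$
Since $\deg r\le2$, we get $r\in I_\sigma$, and so $\tilde f\in\tilde I_\sigma$. Thus each $\tilde I_\sigma$ is generated by the chosen lifts of its generators.

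For a relation $\nu=(u;\mathbf g)$ it follows that $\tilde u\in(\tilde{\mathbf g})+(\tilde{\mathbf a}_\nu)(\tilde{\mathbf a}'_\nu)$. By degrees, $\tilde u\in(\tilde{\mathbf g})$. Rigidity of the system gives a trivialization of $\tilde R$ in which every $\tilde I_\sigma$ is constant. Then $\tilde\Sigma$ contains the constant deformation of $\Sigma$, and equals it by flatness. ∎

## 3. A family of trilinear forms

### 3.1 Definitions

Indices $i,j$ are taken modulo $3$. Fix
$$d=75,\qquad h=\tbinom{77}{2}=2926,\qquad e=4876,\qquad W=k^e.$$
Let $m\ge2d$ be a large multiple of $3$, and put $(m_1,m_2,m_3)=(m,m+d,m)$. On three projective planes $P_1,P_2,P_3$ set
$$H_j=H^0(\mathcal O_{P_j}(d)),\quad M_j=H^0(\mathcal O_{P_j}(m_j)),\quad N_j=H^0(\mathcal O_{P_j}(m_j+d)).$$
Multiplication embeds $H_j$ in $\Lambda_j=\operatorname{Hom}(M_j,N_j)$. Define
$$\mathbf V_i=M_{i+1}\otimes N_{i-1}^*,\qquad \mathbf U_i=H_i\otimes N_{i+1}\otimes M_{i-1}^*,\qquad \mathbb T=\operatorname{Hom}(W,H_1\otimes H_2\otimes H_3).$$
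Since $(\mathbf V_1\otimes\mathbf V_2\otimes\mathbf V_3)^*=\Lambda_1\otimes\Lambda_2\otimes\Lambda_3$, each $w\in\mathbb T$ is a form
$$F_w:\mathbf V_1\otimes\mathbf V_2\otimes\mathbf V_3\otimes W\to k.$$
For each $i$, this form is the pairing of two maps defined by multiplication and contraction:
$$\mu_i(w):\mathbf V_i\otimes W\to\mathbf U_i,\qquad \pi_i:\mathbf V_{i+1}\otimes\mathbf V_{i-1}\twoheadrightarrow\mathbf U_i^*.$$
We write $\pi_i$ as a product. For $\{i,j,l\}=\{1,2,3\}$, the induced map $\mathbf V_j\otimes\mathbf U_l\to\mathbf V_i^*$ is surjective, because $H\otimes M\to N$ and $H\otimes N^*\to M^*$ are.

The group $G=\mathrm{PGL}_3^3$ acts on these spaces, and trivially on $W$. Let $\hat G=G\times\mathbb G_m$, where $\mathbb G_m$ scales $H_1$ and $N_1$. All the constructions are $\hat G$-equivariant.

**Lemma 3.1.** *Let $\gamma,\rho,\lambda$ be endomorphisms of $H_j,M_j,N_j$ such that $\lambda(\eta f)=\gamma(\eta)f+\eta\rho(f)$ for all $\eta,f$. Up to adding scalars, they are induced by one element of $\mathfrak{sl}_3$. In particular, if one is scalar, all are.*

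*Proof.* A base-point-free subspace of $H_j$ generates $N_j$, since $m_j\ge2d$. Hence the functionals on $N_j$ that give a rank-one form on $H_j\otimes M_j$ are exactly the nonzero multiples of point evaluations. An automorphism of the multiplication map therefore preserves the three Veronese surfaces compatibly. So it is induced by $\mathrm{PGL}_3$ up to scalars. Now pass to Lie algebras. ∎

**Lemma 3.2.** *Let $a,b\in\mathbf V_i=\operatorname{Hom}(N_{i-1},M_{i+1})$. Then $b\in ka$ in each of these cases:*

1. *$a$ is surjective and $b\mathbf V_{i-1}\subset a\mathbf V_{i-1}$;*
2. *$a$ is bijective and $b\mathbf V_{i+1}\subset a\mathbf V_{i+1}$.*

*Proof.* In (1), there is $\lambda\in\operatorname{End}N_{i+1}$ with $\eta\, b(g)=\lambda(\eta\, a(g))$ for all $\eta,g$. Thus $b=\rho a$ for some $\rho$, and $\rho$ is scalar by Lemma 3.1. In (2), there is $\rho\in\operatorname{End}M_{i-1}$ with $b(\eta f)=a(\eta\rho(f))$. Lemma 3.1 shows that $a^{-1}b$ is scalar. ∎

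By the choice of the $m_j$, a general element of $\mathbf V_1$ is bijective, and general elements of $\mathbf V_2$ and $\mathbf V_3$ are surjective.

### 3.2 General position

Put $B_i=P_{i+1}\times P_{i-1}$. For $s\le3$, a tuple in $\mathbb T^s$ is a linear map to $W^*$ from the sum of $s$ copies of $(H_1\otimes H_2\otimes H_3)^*$. In each copy consider the $h$-dimensional subspaces $H_i^*\otimes\mathrm{ev}_b$, for $b\in B_i$.

Two distinct such subspaces meet in dimension at most one. They meet nontrivially only if they lie in the same copy and have different indices $i$. Call the tuple **good** if:

* (G1) each such subspace injects into $W^*$;
* (G2) the images of any two distinct ones span $W^*$;
* (G3) any three distinct ones with zero intersection have images with zero intersection.

**Lemma 3.3.** *The tuples that are not good form a $\hat G^s$-invariant constructible set of codimension at least $962$.*

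*Proof.* Fix the subspaces; they depend on at most $12$ parameters. Condition (G1) fails in codimension $e-h+1$. Condition (G2) fails in codimension at least $2h-e=976$.

If (G3) fails, there are vectors $u,u',u''$ in the three subspaces, not all equal, with the same image. If $u-u'$ and $u-u''$ are independent, this imposes $2e$ conditions with at most $3h$ parameters. Otherwise it imposes $e$ conditions, and there is a relation $cu+c'u'+c''u''=0$ with $c+c'+c''=0$ and, say, $cc'\ne0$. Given $u''$ and $[c:c':c'']$, the pair $(u,u')$ varies in dimension at most one. So there are at most $h+2$ parameters. Thus (G3) fails in codimension at least $\min(2e-3h,\ e-h-2)=974$. Subtract $12$. ∎

We also use the condition

* (S) the maps $W\otimes H_i^*\to H_{i+1}\otimes H_{i-1}$ induced by $w$ are surjective.

It fails in codimension $eh-h^2+1$. By the Hilbert–Mumford criterion [MFK], the points of $\mathbb T$ that are not $G$-stable have codimension at least $e-24$. Each nontrivial element of $\hat G$ fixes a subspace of codimension at least $e$. So the points with nontrivial $\hat G$-stabilizer have codimension at least $e-25$.

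Remove from $\mathbb T$ the closures of these three loci and of the locus of points that are not good. We obtain an invariant open set $\mathbb T^\circ$, independent of $m$, whose complement has codimension at least $962$.

**Lemma 3.4.** *Let $w\in\mathbb T^\circ$ and $\theta_i\in\operatorname{End}\mathbf V_i$. If $\sum_iF_w\circ\theta_i=0$, then the $\theta_i$ are scalars with sum zero.*

*Proof.* Project the equation to $W^*\otimes\Lambda_1\otimes(\Lambda_2/H_2)\otimes(\Lambda_3/H_3)$. Only the $\theta_1$ term survives. By (S), the map
$$H_2\otimes H_3\to(\Lambda_2/H_2)\otimes(\Lambda_3/H_3)$$
induced by $\theta_1\in\operatorname{End}M_2\otimes\operatorname{End}N_3$ is zero. By Lemma 3.1, the maps from $\operatorname{End}M_j$ and $\operatorname{End}N_j$ to $\operatorname{Hom}(H_j,\Lambda_j/H_j)$ have kernel $k$. Hence $\theta_1\in\operatorname{End}M_2\otimes1+1\otimes\operatorname{End}N_3$. The same holds cyclically.

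The equation now reads $(\gamma_1+\gamma_2+\gamma_3)w=0$, where $\gamma_j:H_j\to\Lambda_j$ has the form $\eta\mapsto\lambda_j\eta-\eta\rho_j$. Reducing modulo $H_j$ and using (S) shows that $\gamma_j(H_j)\subset H_j$. By Lemma 3.1, $\sum\gamma_j$ comes from $\operatorname{Lie}\hat G$. Since $w$ has trivial stabilizer, all its $\mathfrak{sl}_3$ components vanish. So all $\lambda_j,\rho_j$ are scalar. ∎

### 3.3 Pairs and triples

A *slot* is a pair $(w_c,i_c)$ with $w_c\in\mathbb T^\circ$ and $i_c\in\mathbb Z/3$. We consider lists of slots for which the distinct $w_c$ form a good tuple. Two slots are *linked* if they have the same $w$ and different indices.

For three slots put $\Omega=\mathbf V_{i_1}\otimes\mathbf V_{i_2}\otimes\mathbf V_{i_3}\otimes W$. Write $\{a,b,c\}=\{1,2,3\}$, and let $\mathbf Z_c=\ker\mu_{i_c}(w_c)$. If $i_a\neq i_b$, let $l(c)$ be the index different from both. Let $\mathbf I_c\subset\mathbf V_{i_a}\otimes\mathbf V_{i_b}$ be $\ker\pi_{l(c)}$ if $a,b$ are linked, and the whole space otherwise.

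**Proposition 3.5.** *For $m\gg0$, the following hold for all such lists.*

1. *For one slot, $\mu_i(w)$ is surjective.*
2. *For two slots, $\mathbf V_{i_1}\otimes\mathbf V_{i_2}\otimes W\to(\mathbf U_{i_1}\otimes\mathbf V_{i_2})\oplus(\mathbf V_{i_1}\otimes\mathbf U_{i_2})$ is injective.*
3. *For three slots that are not all pairwise linked, $\Omega=\sum_c\mathbf V_{i_a}\otimes\mathbf V_{i_b}\otimes\mathbf Z_c$. Moreover, applying $F$ to the linked pairs gives an isomorphism*
$$\Omega\Big/\sum_c\mathbf I_c\otimes\mathbf Z_c\ \xrightarrow{\ \sim\ }\bigoplus_{c:\ a,b\text{ linked}}\mathbf V_{l(c)}^*\otimes\mathbf V_{i_c}.$$

*Proof.* We use the following consequence of relative Serre vanishing and the Leray spectral sequence.

> (V) Let $\mathcal G$ be coherent on a product $Y\times Z$ of projective varieties. Twist it by a sufficiently high power of an ample bundle on $Y$ and by any line bundle on $Z$. Then its cohomology vanishes in degrees greater than $\dim\operatorname{pr}_Z(\operatorname{supp}\mathcal G)$.

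The sheaves to which we apply this are independent of $m$ and vary in constructible families of finite type. By generic flatness and Noetherian induction, one bound on $m$ works for all lists.

On $B_i$, call $P_{i+1}$ the *positive* factor and $P_{i-1}$ the *negative* factor. Set
$$L_i=\mathcal O(m_{i+1})\boxtimes\omega(-m_{i-1}-d),\qquad E_i=H_i\otimes\mathcal O(d,d).$$
Then $\mathbf V_i=H^2(L_i)$ and $\mathbf U_i=H^2(E_i\otimes L_i)$. The map $\mu_i(w)$ is induced by $w:W\otimes\mathcal O\to E_i$, which is surjective by (G1). Write $K_c$ for its kernel in slot $c$. By (V), $H^3(K_c\otimes L_{i_c})=0$. This proves (1).

For (2), fix general points of the two positive factors. By (G2), $W\otimes\mathcal O\to E_{i_1}\oplus E_{i_2}$ is a subbundle inclusion on the product of the negative factors. By Serre duality and vanishing, the twisted cokernel has no $H^3$. So the induced map on $H^4$ is injective. An element of the kernel in (2) therefore vanishes at general points of the positive factors, and is zero.

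For (3), work on $B_{i_1}\times B_{i_2}\times B_{i_3}$ with $L=L_{i_1}\boxtimes L_{i_2}\boxtimes L_{i_3}$. By (V), $H^6(-\otimes L)$ is right exact on the sequences below. Call a closed set *negligible* if coherent sheaves supported on it have $H^j(-\otimes L)=0$ for $j\ge5$ and $m\gg0$. Finite unions of negligible sets are negligible.

Let $\Xi$ be the locus where two slots with the same index have the same negative coordinate. It is negligible by (V). Outside $\Xi$, condition (G3) gives
$$K_1+K_2+K_3=W\otimes\mathcal O.\tag{3.1}$$
This proves the first assertion of (3).

If $a,b$ are linked, the plane $P_{l(c)}$ occurs in both $B_{i_a}$ and $B_{i_b}$. Let $D_c$ be the corresponding diagonal. Otherwise let $D_c=\emptyset$. Write $J_c$ for its ideal. For a linked pair, $\pi_{l(c)}$ is restriction to this diagonal. Consider the map
$$\frac{W\otimes\mathcal O}{\sum_cJ_cK_c}\longrightarrow\bigoplus_c\Phi_c,\qquad \Phi_c=\frac{W\otimes\mathcal O}{K_a+K_b}\otimes\mathcal O_{D_c}.\tag{3.2}$$
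By (3.1), it is an isomorphism outside $\Xi$ and the intersections $D_c\cap D_{c'}$. Indeed, there $K_c$ generates $(W\otimes\mathcal O)/(K_a+K_b)$.

These intersections are also negligible. For indices $(i,i,i+1)$, the intersection lies in $\Xi$. For indices $(i,i,i-1)$, it identifies two positive copies of $P_{i+1}$ with one negative copy. On the resulting plane, $L$ has degree $m_{i+1}-d-3$. Only two negative planes remain, so (V) applies after filtering a sheaf by powers of the ideal of the intersection. Therefore (3.2) induces an isomorphism on $H^6(-\otimes L)$.

To compute the target, suppose that $l(c)=1$. Then $D_c=P_1\times P_2\times P_3\times B_{i_c}$. The sheaf $\Phi_c$ is pulled back from $\Phi=\operatorname{coker}(W\otimes\mathcal O\to E_2\oplus E_3)$ on $P_1\times P_2\times P_3$. On this product,
$$L_2\otimes L_3=\omega(-d)\boxtimes\omega(-m_2-d)\boxtimes\mathcal O(m_3).$$
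The second direct image of $\Phi\otimes\omega_{P_1}(-d)$ on $P_2\times P_3$ is the cokernel of
$$W\otimes H_1^*\otimes\mathcal O\to \big(H_2\otimes\mathcal O(0,d)\big)\oplus\big(H_3\otimes\mathcal O(d,0)\big).$$
By (S), we may replace the source by $H_2\otimes H_3\otimes\mathcal O$. The cokernel is then $\mathcal O(d,d)$. Leray and (V) give $H^4(\Phi\otimes L_2\otimes L_3)=M_2^*\otimes N_3=\mathbf V_1^*$. Hence $H^6(\Phi_c\otimes L)=\mathbf V_1^*\otimes\mathbf V_{i_c}$, and the map from $\Omega$ is the one given by $F$.

Finally, the image of $H^6(J_cK_c\otimes L)$ in $\Omega$ lies in $\mathbf I_c\otimes\mathbf Z_c$. So the isomorphism obtained from (3.2) factors through a surjection onto $\Omega/\sum\mathbf I_c\otimes\mathbf Z_c$. This proves (3). ∎

Fix such an $m$.

## 4. The base variety

Let $\mathcal M=\operatorname{Proj}k[\mathbb T]^G$, embedded by a suitable Veronese subring. It is normal, and it is arithmetically Cohen–Macaulay by Hochster–Roberts [HR]. The quotient $\mathbb T^\circ\to\mathcal M^\circ$ is a principal $\hat G$-bundle over a smooth open subset of $\mathcal M$. The complement of $\mathcal M^\circ$ has codimension at least $962-25$.

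The spaces $\mathbf V_i,\mathbf U_i$ descend to vector bundles $\mathcal V_i,\mathcal U_i$ on $\mathcal M^\circ$. The maps $F,\mu_i,\pi_i$ descend as well. Put
$$\mathcal Z_i=\ker\mu_i,\qquad \mathcal H=(\mathcal V_1\otimes\mathcal V_2\otimes\mathcal V_3\otimes W)^*.$$
By Lemma 3.4, composition with $F$ gives a map $\bigoplus\mathcal End\,\mathcal V_i\to\mathcal H$ of constant rank, with kernel $\mathcal O^2$. Let $\mathcal H'$ be its image and $\mathcal C$ its cokernel.

**Lemma 4.1.** *The map $\operatorname{End}W\to H^0(\mathcal M^\circ,\mathcal C)$, $\tau\mapsto F\circ\tau$, is surjective.*

*Proof.* The pullback of $\mathcal H'$ to $\mathbb T^\circ$ is a trivial bundle, and $H^1(\mathbb T^\circ,\mathcal O)=0$. Since $\hat G$ is reductive, every section of $\mathcal C$ lifts to an equivariant polynomial map $\mathbb T\to W^*\otimes\Lambda_1\otimes\Lambda_2\otimes\Lambda_3$. Equivariance under $\mathbb G_m$ forces this map to be linear. By Pieri's rule, $H_j$ occurs exactly once in $\Lambda_j$. The claim follows. ∎

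**Proposition 4.2.** *There is a smooth, connected, arithmetically Cohen–Macaulay projective variety $X\subset\mathcal M^\circ$ of dimension $300$, defined over $\mathbb Q$, such that:*

1. *any $s\le3$ distinct points of $X$ are represented by a good tuple;*
2. *$\operatorname{End}W\to H^0(X,\mathcal C)$ is surjective;*
3. *$H^0(X,T_X^{\otimes s}\otimes\mathcal B)=0$ for all $s\ge1$, when $\mathcal B$ is $\mathcal O$, $(\mathcal End\,\mathcal V_i)/\mathcal O$ or $\mathcal C$.*

*Proof.* Cut $\mathcal M$ successively by general rational hypersurfaces of sufficiently high degrees, down to dimension $300$. The result avoids $\mathcal M\setminus\mathcal M^\circ$. It is smooth, connected and arithmetically Cohen–Macaulay.

Any $s\le3$ distinct points impose independent conditions on these hypersurfaces. So each cut lowers the dimension of the set of bad $s$-tuples by at least $s$. Since $300s<962$, we get (1).

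For (2), extend $\mathcal C$ to a reflexive sheaf on $\mathcal M$. A reflexive sheaf $\mathcal G$ on a normal projective variety of dimension at least two has $H^1(\mathcal G(-\delta))=0$ for $\delta\gg0$, by the Enriques–Severi–Zariski lemma. A general hypersurface section is normal, and $\mathcal G$ restricts to a reflexive sheaf on it [HL, §1.1]. So restriction of sections is surjective at every step. Now apply Lemma 4.1.

For (3), choose $c>0$ in advance so that each $\mathcal B$ is a subbundle of a sum of copies of $\mathcal O(c)$ on $\mathcal M^\circ$. By adjunction, $K_X(-300c)$ is ample when the degrees are large. When $K_X$ is ample, all tensor powers of $T_X$ are slope semistable with respect to $K_X$; this follows from the Aubin–Yau and Kobayashi–Lübke theorems [Y, K]. The slope of $T_X^{\otimes s}(c)$ is
$$-\tfrac{s}{300}K_X^{300}+c\,\mathcal O(1)\cdot K_X^{299}<0.$$
So it has no nonzero sections. ∎

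Fix $X$. Choose $\Sigma\subset X$ by Proposition 2.1, let $\mathcal I$ be its ideal sheaf, and put $X^\circ=X\setminus\Sigma$.

## 5. The algebra

Let $n$ be sufficiently large in terms of all previous choices, and put
$$\mathcal F_1=\mathcal I(n),\qquad\mathcal F_2=\mathcal O_X(n),\qquad\mathcal F_3=\mathcal I(2n).$$
For a list of indices $(i_1,\dots,i_s)$ and a coherent sheaf $\mathcal G$ on $X^s$, define
$$\Theta(\mathcal G)=\operatorname{Hom}\Big(p_*\big(\mathcal G\otimes\boxtimes_{i_c\ne3}\mathcal F_{i_c}\big),\ \boxtimes_{i_c=3}\mathcal F_3\Big),$$
where $p$ projects onto the factors with $i_c=3$. This contravariant functor takes box products to tensor products. By relative Serre vanishing, it takes any fixed right exact sequence to a left exact sequence when $n\gg0$.

For a single index $i$ and a vector bundle $\mathcal E$, write $\Gamma_i(\mathcal E)=\Theta(\mathcal E)^*$. Thus
$$\Gamma_i(\mathcal E)=H^0(\mathcal E\otimes\mathcal F_i)\quad(i=1,2),\qquad\Gamma_3(\mathcal E)=H^0(\mathcal E^*\otimes\mathcal F_3)^*.$$
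We have $\mathcal F_1\otimes\mathcal F_2=\mathcal F_3$, $\mathcal Hom(\mathcal F_2,\mathcal F_3)=\mathcal F_1$ and, since $X$ is normal, $\mathcal Hom(\mathcal F_1,\mathcal F_3)=\mathcal F_2$. Let $\delta:X\to X^2$ be the diagonal. For the list $(i,j)$ with $\{i,j,l\}=\{1,2,3\}$, these identities give
$$\Theta(\delta_*\mathcal E^*)=\Gamma_l(\mathcal E).\tag{5.1}$$

Set $V_i=\Gamma_i(\mathcal V_i)$, $U_i=\Gamma_i(\mathcal U_i)$ and $Z_i=\Gamma_i(\mathcal Z_i)$. There are exact sequences
$$0\to Z_i\to V_i\otimes W\xrightarrow{\mu_i}U_i\to0.$$
By (5.1), the surjections $\pi_l:\mathcal V_i\boxtimes\mathcal V_j\to\delta_*\mathcal U_l^*$ induce surjections $V_i\otimes V_j\to U_l^*$. Define
$$A=k\ \oplus\ (V_1\oplus V_2\oplus V_3)\ \oplus\ (U_1^*\oplus U_2^*\oplus U_3^*)\ \oplus\ W^*.$$
The nonzero products of positive-degree summands are the maps $V_i\otimes V_j\to U_l^*$ and the maps $V_l\otimes U_l^*\to W^*$ given by $\mu_l$. The three ways of multiplying $V_1\otimes V_2\otimes V_3$ all give the form induced by $F$, which we again call $F$. So $A$ is commutative and associative.

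Each $w\in\mathbb T^\circ$ is injective by (G2), so $V_1V_2V_3=W^*$. Thus $A$ is generated by $V=A_1$. Write $A=\operatorname{Sym}(V)/\mathfrak a$. The ideal $\mathfrak a$ is generated by the spaces $S^2V_i$, by elements of $V_i\otimes V_j$ with $i\neq j$, and by elements of $V_1\otimes V_2\otimes V_3$.

Multiplication is nondegenerate in the following sense.

* (N) A nonzero element of $V_i$ does not annihilate $V_j$ for $j\ne i$. A nonzero element of $A_2$ does not annihilate $V$.

The first statement follows by applying (5.1) to the surjection $\mathcal V_j\boxtimes\mathcal U_l\to\delta_*\mathcal V_i^*$. The second is the surjectivity of the $\mu_i$. Hence the socle of $A$ is $A_3=W^*$. Also $\dim V\to\infty$ as $n\to\infty$. It remains to prove that $T^1(A)=0$.

## 6. Deformations of degree zero

Let $\varphi\in\operatorname{Hom}(\mathfrak a,A)$ have degree zero. Extend $\varphi|_{\mathfrak a_3}$ linearly to $S^3V\to W^*$, and regard the extension as a form $\beta$ on $S^3V\otimes W$. For $q\in\mathfrak a_2$ and $\sum v_r\otimes u_r\in Z_i$, we have
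$$\sum_r\beta(qv_r,u_r)=\sum_r\langle\varphi(q)v_r,u_r\rangle=0.\tag{6.1}$$
We shall prove that there are $\theta\in\operatorname{End}V$ and $\tau\in\operatorname{End}W$ with
$$\beta=F\circ D_\theta+F\circ\tau,\tag{6.2}$$
where $D_\theta$ is the derivation extending $\theta$. Given this, $\varphi-D_\theta$ vanishes on $\mathfrak a_3$. By (N) it also vanishes on $\mathfrak a_2$. So (6.2) implies $T^1(A)_0=0$.

### 6.1 Passage to sheaves

Fix indices $(i_1,i_2,i_3)$. On $X^3$ put $\boldsymbol\Omega=(\mathcal V_{i_1}\boxtimes\mathcal V_{i_2}\boxtimes\mathcal V_{i_3})\otimes W$. For $\{a,b,c\}=\{1,2,3\}$, define sheaves as follows.

* If $i_a\ne i_b$, let $\mathcal K_c=\ker(\mathcal V_{i_a}\boxtimes\mathcal V_{i_b}\to\delta_*\mathcal U_{l(c)}^*)$ and $\mathcal D_c=\delta_*\mathcal V_{l(c)}^*\boxtimes\mathcal V_{i_c}$.
* If $i_a=i_b$, let $\mathcal K_c=\mathcal V_{i_a}\boxtimes\mathcal V_{i_b}$ and $\mathcal D_c=0$.

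The form $F$ gives surjections $\boldsymbol\Omega\to\mathcal D_c$, and hence a map
$$\kappa:\ \mathcal Q=\boldsymbol\Omega\Big/\sum_c\mathcal K_c\boxtimes\mathcal Z_{i_c}\ \longrightarrow\ \mathcal D=\bigoplus_c\mathcal D_c.$$

The component of $\beta$ on $V_{i_1}\otimes V_{i_2}\otimes V_{i_3}\otimes W$ lies in $\Theta(\mathcal Q)$. To see this, contract it with an element of $Z_{i_c}$. By (6.1), the result is zero if $i_a=i_b$, and lies in $U_{l(c)}$ otherwise. In both cases its image in $\Theta(\mathcal K_c)$ is zero.

**Lemma 6.1.** *If two indices coincide, $\kappa$ is an isomorphism. For the indices $(1,2,3)$, it is an isomorphism outside the small diagonal $\Delta$.*

*Proof.* At each point in question, Propositions 3.5(3) and 4.2(1) show that $\kappa$ is an isomorphism on fibres. They also show that, near this point, $\boldsymbol\Omega$ is the sum of the three subbundles $\mathcal V_{i_a}\boxtimes\mathcal V_{i_b}\boxtimes\mathcal Z_{i_c}$.

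The image of the $c$-th subbundle in $\mathcal Q$ is annihilated by the ideal of the diagonal $x_a=x_b$. It maps to zero in $\mathcal D_a$ and $\mathcal D_b$, and it maps onto $\mathcal D_c$. Since $\mathcal D_c$ is locally free on that diagonal, $\kappa$ has a local section. Its kernel is therefore a direct summand with zero fibre, and vanishes. ∎

It follows that $\beta$ vanishes on $S^3V_i\otimes W$. For $\{i,j,l\}=\{1,2,3\}$, Lemma 6.1 and (5.1) give maps $\psi,\psi':V_i\to V_l$ with
$$\beta(v,v',u)=F(\psi v,v',u)+F(v,\psi'v',u)\qquad(v,v'\in V_i,\ u\in V_j).$$
By symmetry, we may replace both maps by their average. This gives the off-diagonal blocks of $\theta$ in (6.2).

### 6.2 The component $(1,2,3)$

Put $\mathcal E_1=\mathcal V_1(n)$, $\mathcal E_2=\mathcal V_2(n)$ and $\mathcal E_3=\mathcal V_3^*(2n)$. Put
$$S_1=H^0(\mathcal I\mathcal E_1)=V_1,\qquad S_2=H^0(\mathcal E_2)=V_2,\qquad S_3=H^0(\mathcal I\mathcal E_3)=V_3^*.$$
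Then $\mathcal H=\mathcal Hom(\mathcal E_1\otimes\mathcal E_2\otimes W,\mathcal E_3)$, and the remaining component is a map $\beta:S_1\otimes S_2\otimes W\to S_3$.

For an open set $U\subset X$ and linear maps $\theta_i:S_i\to\mathcal E_i(U)$, write
$$\partial\theta=\theta_3F-F\theta_1-F\theta_2.$$
Also write $[\mathcal G]=p_{3*}(\mathcal G\otimes(\mathcal F_1\boxtimes\mathcal F_2))$. Thus $\beta$ is a map $[\mathcal Q]\to\mathcal F_3\subset\mathcal O(2n)$. Triples $\theta$ are the same as maps $[\mathcal D]|_U\to\mathcal O_U(2n)$. With the evident signs, $\partial$ is composition with $\kappa$.

**Step 1. Locally on $X^\circ$, we have $\beta=\partial\theta+B$ with $B$ a bidifferential operator.**

Let $J$ be the ideal of $\Delta$. By Lemma 6.1 and Artin–Rees, there are integers $r,r'$ and a subsheaf $\mathcal Q'\subset\mathcal Q$ such that $J^r\mathcal Q\subset\mathcal Q'$ and $\kappa$ maps $\mathcal Q'$ isomorphically onto $J^{r'}\mathcal D$. Choose $r''\ge r$ with $J^{r''}\mathcal D\subset\kappa(J^r\mathcal Q)$. We may take $r\ge2$, and these integers are independent of $n$.

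On $X^\circ$, the sheaf $[\mathcal D/J^{r'}\mathcal D]$ is a sum of bundles of principal parts, so it is locally free. Hence the map on $[J^{r'}\mathcal D]$ induced by $\beta$ extends locally to $[\mathcal D]$. Call the extension $\theta$. Then $B=\beta-\partial\theta$ factors through $[\boldsymbol\Omega/J^r\boldsymbol\Omega]$. That is, $B$ is a bidifferential operator of total order less than $r$.

For two such decompositions, the difference of the $\theta$'s factors through $[\mathcal D/J^{r''}\mathcal D]$. So it is a triple of differential operators. For $n\gg0$, the spaces $S_i$ generate all jets of order $r''$ on $X^\circ$. Identities between these operators can therefore be checked on the $S_i$.

**Step 2. We may take $B$ of order zero.**

Write $T=T_X$, and let $s\ge1$. If the $\theta_i$ are differential operators of order at most $s$, then the order-$s$ symbol of $\partial\theta$ is given by the bundle map
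$$\bigoplus_iS^sT\otimes\mathcal End\,\mathcal E_i\to S^s(T\oplus T)\otimes\mathcal H,\qquad(\sigma_i)\mapsto\sigma_3(p+q)F-F\sigma_1(p)-F\sigma_2(q),\tag{6.3}$$
where $p,q$ are cotangent vectors. By Lemma 3.4, an element of the kernel is scalar-valued and satisfies $\sigma_3(p+q)=\sigma_1(p)+\sigma_2(q)$. So the kernel is zero for $s\ge2$. For $s=1$ it is the diagonal copy of $T$.

Let $\mathcal C_s$ be the cokernel of (6.3). Filter the source by its scalar part, and filter $\mathcal H$ by $\mathcal O F\subset\mathcal H'\subset\mathcal H$. We have $\mathcal H'/\mathcal OF=\bigoplus(\mathcal End\,\mathcal V_i)/\mathcal O$, and (6.3) is injective on this graded piece.

It follows that $\mathcal C_s$ is an iterated extension of bundles $\mathcal T\otimes\mathcal B$. Here $\mathcal B$ is one of the bundles in Proposition 4.2(3), and $\mathcal T$ is associated with a $\mathrm{GL}_{300}$-equivariant quotient of $S^s(k^{300}\oplus k^{300})$. Such a $\mathcal T$ is a direct summand of a sum of copies of $T^{\otimes s}$. Therefore
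$$H^0(X^\circ,\mathcal C_s)=H^0(X,\mathcal C_s)=0.$$

Suppose all the local operators $B$ have order at most $s$, with $s\ge1$. The differences of the $\theta$'s also have order at most $s$, since (6.3) is injective in higher orders. So the symbols of the $B$'s define a section of $\mathcal C_s$ on $X^\circ$, which must vanish. Modifying the $\theta$'s locally lowers the order of the $B$'s. Step 2 follows by descending induction.

**Step 3. The decompositions extend across $\Sigma$.**

Let $\mathcal A$ be the sheaf of triples of differential operators of order at most one on $\mathcal E_1,\mathcal E_2,\mathcal E_3$ having a common scalar symbol. It is a vector bundle on $X$, with an exact sequence
$$0\to\bigoplus\mathcal End\,\mathcal E_i\to\mathcal A\to T\to0.$$
The operator $\partial$ maps $\mathcal A$ to $\mathcal H$. By the description of the kernel of (6.3), the decompositions in Step 2 differ by sections of $\mathcal A$.

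Take an affine cover of $X$. Since $\operatorname{codim}\Sigma\ge3$, each member $U$ satisfies $H^1(U\setminus\Sigma,\mathcal A)=0$. So there is a decomposition on $U\setminus\Sigma$. Sections of vector bundles extend across $\Sigma$, and we obtain
$$\beta=\partial\theta^U+B^U,\qquad B^U\in\mathcal H(U),\qquad\theta^U-\theta^{U'}\in\mathcal A(U\cap U').$$
Let $v_{UU'}\in T(U\cap U')$ be the symbol of the last difference.

**Step 4. These data define a deformation of $(X,\Sigma)$.**

On $S_1\otimes S_2\otimes W$, the maps $\beta$, $B^U$ and $F\theta_2^U$ take values in $\mathcal I\mathcal E_3$. Hence
$$\theta_3^UF\equiv F\theta_1^U\pmod{\mathcal I}.\tag{6.4}$$

The cokernel of $\boldsymbol\Omega\to\mathcal D_1\oplus\mathcal D_3$ is a quotient of each summand. It is therefore annihilated by the ideals of both diagonals, and so by $J$. Its fibres are one-dimensional by Lemma 3.4. The difference of the trace maps thus identifies it with $\mathcal O_\Delta$.

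By (6.4), the pair $(\theta_1^U,\theta_3^U)$ modulo $\mathcal I$ factors through $[\mathcal O_\Delta]=\mathcal I(2n)$. In other words, there is $\phi_U\in\operatorname{Hom}(\mathcal I|_U,\mathcal O_\Sigma|_U)$ such that both $\theta_1^U$ and $\theta_3^U$ reduce to
$$\phi_U\otimes1:\mathcal I\mathcal E_i\to\mathcal E_i/\mathcal I\mathcal E_i.$$
The Leibniz rule gives $\phi_U-\phi_{U'}=v_{UU'}|_{\mathcal I}$ modulo $\mathcal I$. These are exactly the gluing data of a first-order deformation of $(X,\Sigma)$.

This deformation is trivial. So there are vector fields $v_U$ with $v_{UU'}=v_U-v_{U'}$ and $\phi_U=v_U|_{\mathcal I}$ modulo $\mathcal I$. Lift $v_U$ to $\mathcal A(U)$, subtract the lift from $\theta^U$, and adjust $B^U$. Now the differences $\theta^U-\theta^{U'}$ are $\mathcal O$-linear, and $\theta_i^U$ takes values in $\mathcal I\mathcal E_i$ for $i=1,3$.

**Step 5. Gluing.**

The $B^U$ now define a global section of $\mathcal C$. By Proposition 4.2(2), we may subtract some $F\circ\tau$ from $\beta$ and assume that $B^U\in\mathcal H'(U)$. Absorb $B^U$ into $\theta^U$ by adding $\mathcal O$-linear endomorphisms. Then $\beta=\partial\theta^U$.

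The differences $\theta^U-\theta^{U'}$ now lie in $\ker(\bigoplus\mathcal End\,\mathcal E_i\to\mathcal H)=\mathcal O^2$. Since $H^1(X,\mathcal O)=0$, the $\theta^U$ can be made to glue. These last modifications are $\mathcal O$-linear, so they preserve $\mathcal I\mathcal E_i$. We obtain $\theta_i\in\operatorname{End}S_i$ with $\beta=\partial\theta$.

This completes the proof of (6.2). Hence $T^1(A)_0=0$.

## 7. The other degrees

**Degrees at least $2$.** Here $\operatorname{Hom}(\mathfrak a,A)$ is zero, because $A_{\geq4}=0$.

**Degree $1$.** We claim that for all $i,j$ the map
$$V_i\otimes V_j\otimes W\to(U_i\otimes V_j)\oplus(V_i\otimes U_j)$$
is injective. By Proposition 3.5(2), it is induced by a subbundle inclusion on $X^2$.

* If $i,j\ne3$, use left exactness of $H^0$.
* If $i=j=3$, apply Serre vanishing to the dual surjection.
* If $i\ne3$ and $j=3$, evaluate the first factor at $x\in X^\circ$. Serre vanishing on the second factor, uniformly in $x$, shows that a kernel element vanishes at every such $x$.

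By symmetry, $S^2V\otimes W\to V\otimes A_2^*$ is therefore injective. Dually, every linear map $S^2V\to A_3$ is the restriction of a derivation. A degree-one homomorphism $\mathfrak a\to A$ is determined by its values on $\mathfrak a_2$. So $T^1(A)_1=0$.

**A reduction for negative degrees.** Suppose that $\varphi:\mathfrak a\to A$ has negative degree and vanishes on every $S^2V_i$. Then $\varphi=0$, for the following reason. If $q\in\mathfrak a\cap(V_i\otimes V_j)$, then $V_iq$ and $V_jq$ lie in the ideal generated by the spaces $S^2V_l$. So $V_i$ and $V_j$ annihilate $\varphi(q)\in A_{\le1}$, and $\varphi(q)=0$ by (N). Similarly, if $q\in\mathfrak a\cap(V_1\otimes V_2\otimes V_3)$, then $V$ annihilates $\varphi(q)\in A_{\le2}$, and $\varphi(q)=0$.

**Degrees at most $-2$.** For linearly independent $a,a'\in V_i$, we have $\varphi(a^2)a'=\varphi(aa')a$ with scalar coefficients. So $\varphi(a^2)=0$, and the reduction gives $\varphi=0$.

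**Degree $-1$.** For $x\in V$, the map $x\varphi$ has degree zero. By Section 6, it is the restriction of a derivation. Hence $V\varphi(a^2)\subset Va$ for $a\in V_i$. Comparing the summands of $A_2$ and using (N), we find that $b=\varphi(a^2)$ lies in $V_i$ and satisfies
$$bV_j\subset aV_j\qquad(j\ne i).\tag{7.1}$$

First let $\{i,j\}=\{1,2\}$, and let $a\in V_i$ be general. Evaluate (7.1) at general points of $X$. Lemma 3.2 gives $b=fa$ for a rational function $f$. Multiplication by $f$ preserves the nonzero finite-dimensional space $aV_j$, so $f$ is constant. Thus $\varphi(a^2)\in ka$ for all $a\in V_i$. Since $\varphi(a^2)$ is quadratic in $a$, there is a linear form $\lambda_i$ with
$$\varphi(aa')=\lambda_i(a)a'+\lambda_i(a')a\qquad(a,a'\in V_i).\tag{7.2}$$

Now let $i=3$. Let $C\subset V_3=S_3^*$ be the set of functionals that factor through evaluation at a single point of $X^\circ$. It is irreducible and spans $V_3$. Take a general $a\in C$, supported at $x$.

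For $n\gg0$, the sections in $U_1$ vanishing at $x$, multiplied by $V_2$, span the sections in $S_3$ vanishing at $x$. This is Serre vanishing applied to $\mathcal U_1\boxtimes\mathcal V_2\twoheadrightarrow\delta_*\mathcal V_3^*$, uniformly in $x$. So (7.1) with $j=2$ shows that $b$ also factors through evaluation at $x$. Lemma 3.2(1) then gives $\varphi(a^2)\in ka$. The same argument with two points gives $\varphi(aa')\in ka+ka'$ for general $a,a'\in C$.

For general $a\in C$, the map $a'\mapsto\varphi(aa')$ thus induces an endomorphism of $V_3/ka$. General elements of $C$ are eigenvectors of it. Since $C$ is irreducible and spans, this endomorphism is a scalar $\lambda(a)$. So
$$\varphi(aa')=\lambda(a)a'+\ell_a(a')a$$
with $\ell_a$ linear. By symmetry, $\ell_a(a')=\lambda(a')$ for general $a,a'\in C$. Hence $\lambda$ is generically the restriction of a linear form $\lambda_3$, and (7.2) holds for $i=3$.

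Subtract from $\varphi$ the derivation given by $(\lambda_1,\lambda_2,\lambda_3)\in V^*$. The result vanishes on every $S^2V_i$, so it is zero by the reduction.

Thus $T^1(A)=0$. All choices were made over $\mathbb Q$, and the Theorem is proved. ∎

## 8. Consequences and sharpness

**Corollary 8.1.** *Let $A$ be as in the Theorem, and let $\ell=\dim A$.*

1. *Nonreduced rigid finite local algebras exist over every field of characteristic zero or of sufficiently large characteristic.*
2. *The orbit of $A$ is open in the scheme of commutative unital algebra structures on $k^\ell$.*
3. *For $r\ge\dim A_1$, the scheme $\operatorname{Hilb}_\ell(\mathbb A^r)$ has a generically smooth irreducible component whose general point is isomorphic to $\operatorname{Spec}A$.*

*Proof.* The space $T^1$ consists of symmetric Hochschild 2-cocycles modulo coboundaries. Its vanishing is an open rank condition on the structure constants. Spreading out over $\mathbb Z[1/N]$ gives (1).

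The same description shows that the orbit and the ambient scheme have the same tangent space at $A$. This gives (2).

The morphism from the Hilbert scheme to the stack of finite algebras is smooth, since algebra generators lift. So the subschemes isomorphic to $\operatorname{Spec}A$ form a smooth open subset. This subset is irreducible, being the image of the open set of generating tuples in $A^r$. This gives (3). ∎

**Proposition 8.2.** *In characteristic zero, no local algebra $(A,\mathfrak m)$ with $\mathfrak m\ne0$ and $\mathfrak m^3=0$ is rigid.*

*Proof.* We may assume the ground field is algebraically closed. Such an algebra is graded, say with Hilbert function $(1,n,r)$. If $r\le2$, it is smoothable: see [CEVV, §4] for $r=1,2$, while for $r=0$ it is monomial. So assume $r\ge3$, and put $c=\binom{n+1}2-r$.

If $c\ge3$, then $n\ge3$. The Grassmannian of spaces of quadratic relations has dimension $rc\ge3\binom{n+1}2-9>n^2-1$. Hence $T^1(A)_0\ne0$.

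If $c\le2$, the ideal has at least $\binom{n+2}3-cn>n$ minimal cubic generators; note that $c=0$ when $n=2$. These generators can be sent arbitrarily to $A_2$. The derivations of degree $-1$ span at most $n$ dimensions, so $T^1(A)_{-1}\ne0$. ∎
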